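\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ud}{\dot{\mathcal{U}}}
\newcommand{\Us}{\mathcal{U}^*}
\newcommand{\DU}{\mathcal{DU}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\Lo}{\otimes^{\mathbf{L}}}
\newcommand{\Cu}{\mathrm{cup}}
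\newcommand{\Ca}{\mathrm{cap}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\hgt}{ht}

\title{Categorified quantum groups and\\ their derived highest weight representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Additive highest weight representations of a categorified quantum group are
governed by the equivariant cohomology of a point. We compute the ring that takes
its place for actions on derived categories, for every highest weight in types
$A$, $D$ and $E$ in characteristic zero. It is a polynomial ring on infinitely
many generators, determined by a principal nilpotent element, and equivariant
cohomology is its part in homological degree zero. We deduce that isotypic derived
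2-representations are the same as dg categories linear over this ring.
\end{abstract}

\section{Introduction}

Let $\g$ be a simple Lie algebra of type $A$, $D$ or $E$ and rank $r$, with simple
roots $\alpha_i$. Lusztig's modified quantum group $\dot{\mathbf U}$ is generated
by idempotents $1_\mu$, one for each weight, and by elements $E_i1_\mu$ and
$F_i1_\mu$ that change the weight by $\pm\alpha_i$. If $\lambda$ is dominant, then
\begin{equation}\label{eq_classical}
 1_\lambda\,\big(\dot{\mathbf U}/\langle 1_\mu:\mu\not\leq\lambda\rangle\big)\,1_\lambda
 =\mathbb{Q}(q).
\end{equation}
For this reason a multiple of the irreducible representation $V_\lambda$ is
determined by a vector space, namely its space of highest weight vectors.

The algebra $\dot{\mathbf U}$ is categorified by the 2-category $\Ud$ of Lauda,
Khovanov--Lauda and Rouquier \cite{Lau1,KL3,Rou}, which we take over a field $\kk$
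of characteristic zero. For $\mathfrak{sl}_2$, Chuang and Rouquier \cite{CR}
showed that categorifications with nilpotent dots are built from the cohomology
rings of Grassmannians. Lauda \cite{Lau2} found larger categorifications of the
same representations $V_N$ using $GL(N)$-equivariant cohomology, and offered them
as a guide to the general form of the theory. Rouquier \cite{Rou} proved that they
are universal among additive highest weight 2-representations. In general the
additive analogue of \eqref{eq_classical} is
\begin{equation}\label{eq_additive}
 \End_{\Us/\langle\one_\mu:\,\mu\not\leq\lambda\rangle}(\one_\lambda)
 =H_\lambda\cong\bigotimes_i H^*_{GL(\lambda_i)}(pt),
 \qquad \lambda_i=(\lambda,\alpha_i),
\end{equation}
where $\Us$ is the version of $\Ud$ with 2-morphisms of all degrees. Isotypic
additive 2-representations are obtained from $H_\lambda$-linear categories
\cite{Rou,Web1}.

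Many actions of $\Ud$ are on derived categories, such as those on coherent sheaves
\cite{CKL} and those used in knot homology \cite{Web1}. To separate the isotypic
layers of such an action one takes Verdier quotients. The quotient in
\eqref{eq_additive} must then be a Verdier quotient too, and the ring to be
computed is
\begin{equation}\label{eq_derived}
 H_*(A_\lambda)=\bigoplus_{p,s\in\mathbb{Z}}
 \Hom_{K^b(\Ud)/\langle\one_\mu:\,\mu\not\leq\lambda\rangle}
 \big(\one_\lambda[p]\{s\},\one_\lambda\big).
\end{equation}
We call $p$ the homological degree and $s$ the internal degree.

Here we determine this ring and the dg algebra $A_\lambda$ behind it.
Theorem~\ref{thm_ring} states that $A_\lambda$ is equivalent to a polynomial ring
$S_\lambda$ with zero differential. All generators have even homological degree,
and those of degree $2k$ are counted by internal degree by the series
\begin{equation}\label{eq_count}
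 w_k(q)=\frac{1}{1-q^2}\Big(\sum_{\hgt\alpha=k}q^{2(\lambda+\rho,\alpha)+2}
 \;-\sum_{\hgt\alpha=k+1}q^{2(\lambda+\rho,\alpha)}\Big).
\end{equation}
The sums run over positive roots, except that for $k=0$ the first sum means
$rq^2$. For $\mathfrak{sl}_2$ this gives
\begin{equation}\label{eq_sl2}
 S_N=H^*_{GL(N)}(pt)\otimes\kk[u_{N+2},u_{N+3},u_{N+4},\dots],
\end{equation}
with $u_j$ in homological degree $2$ and internal degree $2j$. For $\lambda=0$ the
additive ring $H_\lambda$ is just $\kk$, whereas $S_\lambda$ has an infinite
family of generators in homological degree $2m$ for each exponent $m$ of $\g$.

In Theorem~\ref{thm_class} we deduce the derived form of the classification of
Chuang and Rouquier. Isotypic derived 2-representations of highest weight
$\lambda$ are equivalent to $S_\lambda$-linear dg categories, and every derived
2-representation with finitely many weights has a finite filtration with isotypic
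layers. We do not classify the extensions between the layers.

\bigskip

The new generators already act in the smallest examples. The class $u_2$ is the
periodicity of the singularity category of $H^*(\mathbb{P}^1)$
(Remark~\ref{rem_period}). They also show that a derived action of $\Ud$ is not
determined by the functors $\E_i$, $\F_i$ with their dots and crossings, in
contrast with the additive case \cite{CL,Br1}. Finally, they make the derived
endomorphisms of the trivial 2-representation into a polynomial ring with
generators in twice the degrees of the basic invariants of $\g$
(Corollary~\ref{cor_schur}).

The closest earlier computations concern projectors in type $A$ link homology.
Hogancamp constructed periodicity operators on categorified Jones--Wenzl
projectors, and showed that the categorified one-row Young symmetrizer has a
polynomial endomorphism ring \cite{Hog1,Hog2}. The one-column case is in
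\cite{AH}, and a conjecture for all Young symmetrizers is in \cite{GNR}. Those
results concern the Bar-Natan category or Soergel bimodules on a fixed number of
strands. Highest weight projectors for categorical actions were constructed by
Cautis \cite{Cau}, and a general Morita theory of dg 2-representations is
developed in \cite{LM}.

Our proof computes $\Tor^{A_\lambda}(\kk,\kk)$ by filtering a bar complex by the
number of strands. The first page of the spectral sequence is the enveloping
algebra of the Lie superalgebra $\n[z]\oplus\mathfrak{b}[z]\,dz$, where
$\n\subset\mathfrak{b}$ are the standard nilpotent and Borel subalgebras. Its
differential is the bracket with $\sum_i\pm f_i\,z^{\lambda_i}dz$. This is
injective on $\n[z]$, and its cokernel gives the generators of $S_\lambda$. The
filtration comes from the triangular structure studied by Brundan \cite{Br2}.
Zhou \cite{Zhou} used such a filtration to construct resolutions over the
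nil-Brauer algebra.

\section{The 2-category $\Ud$}

Write $a_{ij}=(\alpha_i,\alpha_j)$, let $e_i,h_i,f_i$ be Chevalley generators of
$\g$, and choose signs $\epsilon_i=\pm1$ that are opposite on adjacent vertices.
All modules and complexes carry an internal grading. Signs and parities refer to
the homological grading only.

\subsection{The 2-category $\Us$}

We use the 2-category of \cite{KL3}. Its 1-morphisms are sums of shifts of words
in the $\E_i$ and $\F_i$, drawn as upward and downward strands, and its
2-morphisms are linear combinations of dotted diagrams. The Karoubi envelope of
its degree zero part is $\Ud$. We need the following facts from
\cite[Section~3]{KL3}.

\begin{enumerate}[(U1)]
\item The 1-morphisms $\E_i$ and $\F_i$ are biadjoint, and isotopic diagrams are
equal. The maps $\Cu_i\colon\one_\mu\to\F_i\E_i\one_\mu$ and
$\Ca_i\colon\F_i\E_i\one_\mu\to\one_\mu$ have degree $\mu_i+1$. Reflection in a
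horizontal line, followed by reversal of orientations, is an involution $\psi$. It
preserves words, degrees and horizontal composition, and reverses vertical
composition.

\item Upward diagrams satisfy the relations of the KLR algebras $R_\beta$ of
\cite{KL1}. These have idempotents $1_\bi$, dots $x_k$ of degree $2$ and crossings
$\tau_k$, numbered from the left. The crossing $\tau1_{ij}$ has degree $-a_{ij}$,
and $\tau^21_{ij}$ equals $0$, $1$ or $x_1+x_2$ when $a_{ij}$ is $2$, $0$ or $-1$.
The elements $\tau_w$, indexed by permutations, form a basis of $R_\beta$ over the
subalgebra generated by dots and idempotents.

\item Let $\sigma\colon\E_i\F_j\to\F_j\E_i$ be the sideways crossing. Modulo
diagrams that factor through a word with fewer letters, dots and crossings slide
through $\sigma$, and $\sigma$ has inverse $(-1)^{\delta_{ij}}\psi(\sigma)$. For
$i\neq j$ the map $\sigma$ is an isomorphism. If $\mu_i\geq0$ then
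$\E_i\F_i\one_\mu$ is the sum of $\F_i\E_i\one_\mu$ and $|\mu_i|$ shifts of
$\one_\mu$. If $\mu_i\leq0$ the same holds with $\E_i$ and $\F_i$ exchanged.

\item For $k\geq1$ let $b_{i,k}\in\End(\one_\mu)$ be the counterclockwise bubble
of degree $2k$. It equals $\Ca_i\,x^{k-\mu_i-1}\,\Cu_i$ when $k>\mu_i$, and is a
fake bubble otherwise. Define $p_{i,k}$ by
\[
 1+\sum_{k\geq1}b_{i,k}(\epsilon_it)^k=\exp\Big(-\sum_{k\geq1}p_{i,k}\,t^k/k\Big).
\]
On a strand labelled $j$ put $z=\epsilon_jx$. By the bubble slide relations, this
series on the left of $\E_j$ is $(1-zt)^{a_{ij}}$ times the series on the right.
Thus
\begin{equation}\label{eq_slide}
 p_{i,k}\,\E_j-\E_j\,p_{i,k}=a_{ij}z^k .
\end{equation}
\end{enumerate}

We also use the nondegeneracy theorem, proved in \cite{Lau1,KL3} for type $A$ and
in \cite{Web2} in general. The ring $\Pi=\End(\one_\mu)$ is the polynomial ring on
the $b_{i,k}$. For words $X$ and $Y$ starting at $\mu$, choose a diagram with the
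least number of crossings for each matching of their letters, and mark a point on
each strand. These diagrams, with any numbers of dots at the marked points, form a
basis of $\Hom(X,Y)$ over $\Pi$ acting on the far right.

For $a\in1_\bj R_\beta1_\bi$ let $a^\E\colon\E_\bi\to\E_\bj$ be the corresponding
upward diagram. Reversing the order of the strands and changing the sign of every
crossing is an automorphism of $R_\beta$. Following it by a half turn gives a
downward diagram $a^\F\colon\F_\bj\to\F_\bi$. So $x_k^\F$ is a dot on the $k$th
strand from the left, and $\tau_k^\F$ is minus a downward crossing. The assignment
$a\mapsto a^\F$ reverses vertical composition and preserves horizontal
composition.

\subsection{Words of weight zero}

Fix a dominant weight $\lambda$ and write $\one=\one_\lambda$. Let $\cA$ be the
monoidal category of words from $\lambda$ to $\lambda$, with 2-morphisms of all
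degrees. The \emph{length} of a word is its number of letters $\E_i$. Let
$\cA_{\leq n}$ be the full subcategory on words of length at most $n$, let $J_n$
be the ideal generated by the words of length less than $n$, and put
$\cC_n=\cA_{\leq n}/J_n$.

Call the words $\F_\bi\E_\bj\one$ \emph{normal}, and let $\cN\subset\cA$ be the
full subcategory they form. By (U3), every word is a summand of a sum of shifts of
normal words of no greater length. Hence $\cN_{\leq n}\subset\cA_{\leq n}$ is a
Morita equivalence.

Let $\cN^0=\bigoplus_n\cN^0_n$ be the subcategory of $\cN$ spanned by the diagrams
$a^\F b^\E$. Let $\cN^+$ be generated by $\cN^0$ and the maps that insert a cup
between $\F_\bi$ and $\E_\bj$, and let $\cN^-=\psi(\cN^+)$.

\begin{lem}[Triangular decomposition]\label{lem_triangular}\
\begin{enumerate}[(a)]
\item If $X$ has length $n$, then the right $\cC_{n-1}$-module $\cA(-,X)/J_{n-1}$
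is free. It has one generator for each way to join two letters of $X$ by a dotted
cup.
\item The maps in $\cN^+$ from length $m$ to length $n$ form the space
$\bigoplus_{\hgt\beta=n}R_\beta\otimes_{R_{n-m}}R_\beta$, where $R_{n-m}$ is the
algebra of diagrams on the first $n-m$ strands. Here $a\otimes b$ stands for $n-m$
nested cups, followed by $a$ on the upward strands and the half turn of $b$ on the
downward strands.
\item Composition gives an isomorphism
$\cN^+\otimes_{\cN^0}\cN^-\otimes\Pi\cong\cN$. The right $\cN^0$-module $\cN^+$
and the left $\cN^0$-module $\cN^-$ are projective.
\end{enumerate}
\end{lem}

\begin{proof}
Choose each basis diagram in the form $ahb$, where $b$ contains the caps, $a$
contains the cups, and $h$ contains the bubbles, the dots on through strands and
the crossings between through strands. We claim that $J_m$ is spanned by the basis
diagrams with fewer than $2m$ through strands. These lie in $J_m$. For the
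converse, by induction on $m$, it suffices to consider a composite
$(ahb)(a'h'b')$ through a word of length $m-1$. It lies in $J_{m-1}$ unless $b$
and $a'$ are identities. In that case $hh'$ is a combination of middle diagrams
modulo $J_{m-1}$. This proves the claim, and (a) follows.

For normal words we may take $a\in\cN^+$, $b\in\cN^-$ and $h\in\cN^0\otimes\Pi$.
Explicitly, $a$ consists of nested dotted cups, a permutation of their upward
legs, and a shuffle of the legs among the through strands on each side. By (U2)
the same data index a basis of the space in (b) as a right $\cN^0_m$-module.
Nondegeneracy now gives (b) and (c).
\end{proof}

In particular $\cC_n$ is Morita equivalent to $\cN_n^0\otimes\Pi$, and
$\cN_n^0=\bigoplus_{\hgt\beta=n}R_\beta\otimes R_\beta^{\rm op}$.

\subsection{Defining the quotient $\cQ_\lambda$}

By a dg category we mean a presentable stable $\infty$-category linear over the
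derived category $D(\kk)$ of internally graded vector spaces. Functors between dg
categories preserve colimits. Let $\DU(\mu,\nu)$ be the derived category of graded
right modules over $\Us(\mu,\nu)$. Its compact objects form $K^b(\Ud(\mu,\nu))$,
and composition makes $\DU=\bigoplus_{\mu,\nu}\DU(\mu,\nu)$ a monoidal dg
category.

\begin{defn}
Let $\cQ_\lambda$ be the quotient of $\DU$ by the localizing two-sided ideal
generated by the $\one_\mu$ with $\mu\not\leq\lambda$. Let $A_\lambda$ be the
derived endomorphism algebra of $\one_\lambda$ in $\cQ_\lambda$.
\end{defn}

The ideal is generated by compact objects, so the homology of $A_\lambda$ is the
ring \eqref{eq_derived}. Write $\overline{\Hom}$ for 2-morphisms in the additive
quotient, so that $H_\lambda=\overline{\Hom}(\one,\one)$. This quotient of $\Pi$
is nonzero, because $\Ud$ acts on modules over cyclotomic KLR algebras
\cite{KK,Web1}.

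\begin{lem}\label{lem_quotient}\
\begin{enumerate}[(a)]
\item The algebra $A_\lambda$ is an $E_2$-algebra, and
$\cQ_\lambda(\lambda,\lambda)\simeq D(A_\lambda)$ as monoidal dg categories. We
have $H_p(A_\lambda)=0$ for $p<0$ and $H_0(A_\lambda)=H_\lambda$.
\item Modules over $H_\lambda$ are the same as $\cA$-modules that vanish on normal
words of positive length. For such modules,
$\Tor^{\cA}(N,M)\cong\Tor^{A_\lambda}(N,M)$.
\item For $X,Y\in\Ud(\lambda,\mu)$ we have
$H_*\Hom_{\cQ_\lambda}(X,Y)\cong\overline{\Hom}(X,Y)\otimes_{H_\lambda}H_*(A_\lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
A word from $\lambda$ to $\mu\not\leq\lambda$ is a summand of a sum of shifts of
words $\F_\bi\E_\bj\one$ with $\bj$ nonempty. Further straightening by (U3) never
removes a rightmost letter $\E_j$. So the ideal meets $\DU(\lambda,\lambda)$ in
the localizing subcategory generated by the category $\cN'$ of normal words of
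positive length. The quotient is therefore compactly generated by the shifts of
its unit, which gives the first statement of (a) by
\cite[Sections~4.8.5 and~7.1.2]{Lur}. By \cite{Dr}, the complex $A_\lambda$ is the
cone of $\cN(-,\one)\Lo_{\cN'}\cN(\one,-)\to\Pi$, which gives the second. The
restriction functor $D(A_\lambda)\to D(\cA)$ is fully faithful. Thus
$A_\lambda\Lo_\cA A_\lambda\simeq A_\lambda$, and (b) follows.

For (c), adjunction reduces us to $X=\one$. The category $\Ud(\lambda,\lambda)$ is
Krull--Schmidt and $\one$ is indecomposable. So $Y$ is a sum of shifts of $\one$
and of summands of objects of $\cN'$, and (c) holds for each of these.
\end{proof}

\section{Hochschild homology of KLR algebras}

Horizontal composition makes $\HH_*(R)=\bigoplus_\beta\HH_*(R_\beta)$ an algebra.
Its degree zero part is known to be $U(\n[z])$ \cite{BHLW,SVV}. We need all
degrees. Let
\[
 \Omega=\HH_*(\kk[z])=\kk[z]\oplus\kk[z]\,dz,
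\]
with $z$ and $dz$ of internal degree $2$ and $dz$ of homological degree $1$. Since
$R_{\alpha_i}=\kk[z]$, each $a\in\Omega$ gives a class $e_i(a)\in\HH_*(R)$. All
brackets below are supercommutators.

\begin{lem}[Presentation]\label{lem_presentation}
The Lie superalgebra $\n\otimes\Omega$ is generated by the elements
$e_i(a)=e_i\otimes a$, linear in $a$, subject only to the relations
\begin{align}
 [e_i(a),e_j(b)]&=0 &&\text{if } a_{ij}\geq0, \label{eq_L1}\\
 [e_i(a),e_j(b)]&=[e_i(1),e_j(ab)] &&\text{if } a_{ij}=-1, \label{eq_L2}\\
 [e_i(1),[e_i(1),e_j(a)]]&=0 &&\text{if } a_{ij}=-1. \label{eq_L3}
\end{align}
\end{lem}

\begin{proof}
Let $\mathfrak{m}$ have this presentation. The surjection
$\mathfrak{m}\to\n\otimes\Omega$ is bijective in heights $1$ and $2$. Suppose that
it is bijective in heights less than $h$, where $h\geq3$, and write $Xa$ for
$X\otimes a$ in these heights.

We first show that $[Xa,Yb]=[X1,Yab]$ for root vectors $X,Y$ of total height $h$.
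By symmetry we may assume $Y=[Y',Y'']$ for root vectors $Y',Y''$. If $[X,Y']$ and
$[X,Y'']$ were both nonzero, the three roots would have pairwise inner products
$-1$, and their sum would have norm zero. So we may assume $[X,Y'']=0$. The Jacobi
identity and the inductive hypothesis then give
\[
 [Xa,Yb]=[Xa,[Y'b,Y''1]]=\big[[X,Y']ab,\,Y''1\big],
\]
which depends only on $ab$.

Now fix $a$. Define a bracket on $\n_{<h}\oplus\mathfrak{m}_h$ by using that of
$\n$ in total height less than $h$, the rule $(X,Y)\mapsto[X1,Ya]$ in total height
$h$, and zero above. By the last paragraph this is a Lie algebra. It satisfies the
Serre relations, by \eqref{eq_L3} when $h=3$, so it receives a map from $\n$.
Letting $a$ vary, we get a surjection $\n_h\otimes\Omega\to\mathfrak{m}_h$ whose
composite with $\mathfrak{m}_h\to\n_h\otimes\Omega$ is the identity.
\end{proof}

The noetherian algebra $R_\beta$ has finite global dimension \cite{BKM}. So an
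$(R_\beta,S)$-bimodule $M$ that is finitely generated over $R_\beta$ induces a map
$\ch_M\colon\HH_*(S)\to\HH_*(R_\beta)$. These maps are additive on exact sequences
of bimodules and compatible with tensor products \cite{Kel}. In particular, they
take the induction product $\circ$ to the product of $\HH_*(R)$.

We recall the following results from \cite[Sections~3 and~4]{BKM}; see also
\cite{KS}. Fix a convex order on the positive roots. For each positive root
$\alpha$ there is an $R_\alpha$-module $\Delta_\alpha$ that is free of finite rank
over its endomorphism ring $\kk[x_\alpha]$, where $\deg x_\alpha=2$. For a Kostant
partition $\pi=(\gamma_1^{m_1},\dots,\gamma_s^{m_s})$ of $\beta$, written in
decreasing order, put
$\Delta_\pi=\Delta_{\gamma_1}^{\circ m_1}\circ\dots\circ\Delta_{\gamma_s}^{\circ m_s}$.
\begin{enumerate}[(K1)]
\item The endomorphism ring of $\Delta_\pi$ is the tensor product of the nilHecke
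algebras $N\!H_{m_k}$, whose dots are the $x_{\gamma_k}$ acting on the factors.
The $\Delta_\pi$ have no higher self-extensions, they can be ordered so that all
$\Ext$ groups vanish in one direction, and they generate the perfect derived
category of $R_\beta$.
\item If $\alpha$ is not simple, there are positive roots $\beta,\gamma$ with sum
$\alpha$ and, up to shifts, an exact sequence
$0\to\Delta_\beta\circ\Delta_\gamma\to\Delta_\gamma\circ\Delta_\beta\to\Delta_\alpha\to0$.
The first map sends $1\otimes v\otimes v'$ to $\tau_w\otimes v'\otimes v$ for a
fixed $w$, so it commutes with $x_\beta$ and $x_\gamma$.
\end{enumerate}

\begin{prop}\label{prop_HH}
The classes $e_i(a)$ define an isomorphism of algebras
$U(\n\otimes\Omega)\cong\HH_*(R)$ that preserves all gradings.
\end{prop}

\begin{proof}
Let $O_m=\kk[z_1,\dots,z_m]$. The algebra $N\!H_m$ is Morita equivalent to
$O_m^{S_m}$, and $\HH_*(O_m)\to\HH_*(N\!H_m)$ becomes the transfer
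$\HH_*(O_m)\to\HH_*(O_m^{S_m})$. The transfer is $S_m$-invariant. It is
surjective, because its composite with the pullback is multiplication by $m!$.
Invariance for $m=2$ gives \eqref{eq_L1} for $i=j$.

For $i\neq j$, right multiplication by the crossing is an injection
$R1_{ij}\to R1_{ji}$ that commutes with the dots $z_i,z_j$ on the two strands. Its
cokernel is zero if $a_{ij}=0$, which completes \eqref{eq_L1}. If $a_{ij}=-1$ the
cokernel is killed by $\tau^2=\pm(z_i-z_j)$. The bracket
$\Omega\otimes\Omega\to\HH_*(R)$ then factors through
$\HH_*(\kk[z_i,z_j]/(z_i-z_j))$, which is \eqref{eq_L2}. The Serre isomorphism
$R1_{iij}\oplus R1_{jii}\cong(R1_{iji})^{\oplus2}$ of \cite{KL1}, in which we
ignore shifts, commutes with the dot on the strand $j$. This gives \eqref{eq_L3}.
By Lemma~\ref{lem_presentation} the homomorphism exists.

By (K1), $R_\beta$ is derived equivalent to a triangular dg algebra with diagonal
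entries $\End(\Delta_\pi)$. Hence the maps $\ch_{\Delta_\pi}$ give
\begin{equation}\label{eq_HHsum}
 \HH_*(R_\beta)\cong\bigoplus_\pi\bigotimes_k\HH_*(N\!H_{m_k}).
\end{equation}
By Solomon's theorem \cite{Sol}, $\HH_*(O_m^{S_m})$ is the space of invariant
differential forms, so it is isomorphic to $\Sym^m\Omega$. The PBW theorem now
shows that $U(\n\otimes\Omega)$ and $\HH_*(R)$ have the same finite dimension in
each degree.

It remains to prove surjectivity. By \eqref{eq_HHsum} and surjectivity of the
transfer, $\HH_*(R)$ is generated by the images $Z_\alpha$ of the maps
$\ch_{\Delta_\alpha}$. In (K2), both $x_\beta$ and $x_\gamma$ act on
$\Delta_\alpha$ by scalar multiples of $x_\alpha$. The scalars are not both zero,
since $\Delta_\alpha$ is infinite dimensional and finite over
$\kk[x_\beta,x_\gamma]$. Thus $\kk[x_\beta,x_\gamma]\to\kk[x_\alpha]$ is
surjective on Hochschild homology, and additivity gives
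$Z_\alpha=[Z_\gamma,Z_\beta]$. Induction on height finishes the proof.
\end{proof}

\section{The length filtration}

\subsection{Defining the spectral sequence}

Let $L$ and $L^*$ be the left and right $\cA$-modules attached to the
$H_\lambda$-module $\kk$. Explicitly,
\[
 L(X)=\overline{\Hom}(\one,X)\otimes_\Pi\kk,\qquad
 L^*(X)=\kk\otimes_\Pi\overline{\Hom}(X,\one).
\]
Horizontal composition gives associative products $L(X)\otimes L(Y)\to L(XY)$, and
likewise for $L^*$. The involution $\psi$ exchanges $L$ and $L^*$.

Let $P_n$ be the bar complex whose part in homological degree $p$ is
\[
 P_n(X)_p=\bigoplus_{X_0,\dots,X_p\in\cA_{\leq n}}
 \cA(X_p,X)\otimes\cA(X_{p-1},X_p)\otimes\dots\otimes\cA(X_0,X_1)\otimes L(X_0).
\]
It is a complex of free $\cA$-modules, and its restriction to $\cA_{\leq n}$
resolves $L$. Put $G_n=P_n/P_{n-1}$, with $P_{-1}=0$. Since length is additive,
the shuffle product gives associative chain maps
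$P_n(X)\otimes P_m(Y)\to P_{n+m}(XY)$, and these descend to the $G_n$. Define
complexes of right modules $P_n^*$ and $G_n^*$ in the same way from $L^*$.

The complexes $L^*\otimes_\cA P_n$ form an increasing filtration of a dg algebra.
By Lemma~\ref{lem_quotient}(b) we obtain a convergent spectral sequence of
algebras
\begin{equation}\label{eq_ss}
 \mathsf{E}^1=\bigoplus_{n\geq0}H_*(L^*\otimes_\cA G_n)\;\Longrightarrow\;
 T:=\Tor^{A_\lambda}(\kk,\kk).
\end{equation}
The term $n=0$ is the exterior algebra $\Lambda=\Tor^\Pi(\kk,\kk)$ on the classes
$[p_{i,k}]$.

The exactness argument in the next lemma is the one used for Coxeter complexes of
Hecke algebras \cite{Kato,LS}.

\begin{lem}[Coxeter complex]\label{lem_coxeter}\
\begin{enumerate}[(a)]
\item For $\cC_n$-modules, $\Tor^{\cA_{\leq n}}$ and $\Tor^{\cC_n}$ agree.
\item The restriction of $G_n$ to $\cA_{\leq n}$ has homology only in degree $n$.
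This homology is a $\cC_n$-module $D_n$, on which $\Pi$ acts through $\kk$.
\item For $\bi,\bj$ of weight $\beta$ and length $n$ we have
$D_n(\F_\bi\E_\bj)\cong1_\bj R_\beta1_\bi$, with internal degree raised by
$(\lambda+\rho,\beta)$. Here $a^\E$ acts as left multiplication by $a$, and
$x_k^\F$ as right multiplication by $x_k$.
\end{enumerate}
\end{lem}

\begin{proof}
We may work with normal words. By Lemma~\ref{lem_triangular}(c), $\cN_{\leq n}$ is
a projective left $\cN^+_{\leq n}$-module, and
$\cC_n=\cN^0_n\otimes_{\cN^+_{\leq n}}\cN_{\leq n}$ as a right module. So for
every module $M$,
\begin{equation}\label{eq_reduce}
 \cC_n\Lo_{\cN_{\leq n}}M\simeq\cN^0_n\Lo_{\cN^+_{\leq n}}M.
\end{equation}
The central subalgebra $\Pi$ acts on the right-hand side through $M$. A projective
$\cN^0_n$-module is projective over $\cN^+_{\leq n}$, so \eqref{eq_reduce} returns
$M$ when $M$ is a $\cC_n$-module. This proves (a).

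The complex $G_n$ is acyclic on words of length less than $n$, so its homology
groups on $\cA_{\leq n}$ are $\cC_n$-modules. Also $\cC_n\otimes P_{n-1}=0$. Hence
$G_n\simeq\cC_n\otimes G_n=\cC_n\otimes P_n$ on $\cA_{\leq n}$, and this is
\eqref{eq_reduce} for $M=L$.

Since $\cN^+$ is a projective right $\cN^0$-module, we can compute
\eqref{eq_reduce} with the normalized bar complex relative to $\cN^0$. The only
normal word on which $L$ is nonzero is $\one$. So the terms of degree $p$ are
indexed by chains $0=n_0<\dots<n_p=n$. For $n\geq1$ these correspond to sets $K$
of $n-p$ simple reflections in $S_n$. By Lemma~\ref{lem_triangular}(b), the term
for $K$ in weight $\beta$ is
\[
 R_\beta\otimes_{R_K}R_\beta
 =\bigoplus_{w\,:\;sw>w\text{ for all }s\in K}R_\beta\otimes\tau_w,
\]
where $R_K$ is the parabolic subalgebra. The differential is the alternating sum
of the projections that enlarge $K$ by one element.

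Filter this complex by the length of $w$. In the associated graded complex, the
part belonging to $w$ is $R_\beta$ tensored with the augmented cochain complex of
the simplex on $\{s:sw>w\}$. It is acyclic unless $w$ is the longest element
$w_0$. So the homology lies in degree $n$, and taking the coefficient of
$\tau_{w_0}$ identifies it with $R_\beta$ as a left module.

The dot $x_k^\F$ multiplies the second tensor factor on the right by $x_{n+1-k}$,
and $\tau_{w_0}x_{n+1-k}=x_k\tau_{w_0}$ modulo shorter terms. Finally, $n$ nested
cups have degree $(\lambda+\rho,\beta)+\sum_{k<l}a_{i_ki_l}$, while $\tau_{w_0}$
has degree $-\sum_{k<l}a_{i_ki_l}$. This proves (b) and (c).
\end{proof}

\subsection{Products of cups}

For a word $X$ of length $n$, the triple $P_{n-2}\subset P_{n-1}\subset P_n$ has a
connecting map
\[
 \delta\colon D_n(X)\longrightarrow H_{n-1}(G_{n-1}(X))
 =\cA(-,X)\otimes_{\cA_{\leq n-1}}D_{n-1}.
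\]
It is natural in $X$ and satisfies the Leibniz rule. The complex $P_0(X)$ has
homology only in degree $0$, because $\cA(\one,X)$ is free over $\Pi$. It follows
that $H_2(P_2(X)/P_0(X))=0$ when $n=2$, so $\delta$ is injective on $D_2$. Since
$L(\F_i\E_i)=0$, the map $\delta$ identifies $D_1(\F_i\E_i)$ with
$\kk[x]\cdot\Cu_i$. Let $\theta_i$ correspond to $\Cu_i$.

\begin{defn}
For $\bi=(i_1,\dots,i_n)$, let $\Theta_\bi\in D_n(\F_\bi\E_\bi)$ be the image of
the product $\theta_{i_1}\cdots\theta_{i_n}$ under the sideways crossings
$\F_{i_1}\E_{i_1}\cdots\F_{i_n}\E_{i_n}\to\F_\bi\E_\bi$.
\end{defn}

\begin{lem}[Crossing slide]\label{lem_theta}
The map $a\mapsto a^\E\Theta_\bi$ is an isomorphism
$1_\bj R_\beta1_\bi\to D_n(\F_\bi\E_\bj)$, and $a^\E\Theta_\bi=a^\F\Theta_\bj$.
\end{lem}

\begin{proof}
The Leibniz rule gives
\[
 \delta(\theta_{i_1}\cdots\theta_{i_n})=\sum_{k=1}^n(-1)^{k-1}
 (\text{cup in position }k)\otimes
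 \theta_{i_1}\cdots\widehat{\theta_{i_k}}\cdots\theta_{i_n}.
\]
These $n$ cups are among the free generators in Lemma~\ref{lem_triangular}(a). By
induction the product is nonzero. So is $\Theta_\bi$, because sideways crossings
are invertible in $\cC_n$.

Dots slide around cups, and in $\cC_n$ they slide through $\sigma$. Therefore
$x_k^\E\Theta_\bi=x_k^\F\Theta_\bi$. Under Lemma~\ref{lem_coxeter}(c),
$\Theta_\bi$ is thus a nonzero element of $1_\bi R_\beta1_\bi$ of degree zero that
commutes with all dots. An element commuting with all dots is a polynomial in them,
as one sees from a longest $\tau_w$ occurring in it. Hence $\Theta_\bi$ is a
nonzero multiple of $1_\bi$, which proves the first claim.

It remains to check the second claim when $a$ is a crossing. By multiplicativity
and (U3) we may take $n=2$. Let $c_i\colon\F_j\E_j\to\F_j\F_i\E_i\E_j$ insert a
cup in the middle, and define $c_j$ similarly. Apply the sideways crossing to
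$\delta(\theta_i\theta_j)=\Cu_i\cdot\theta_j-\theta_i\cdot\Cu_j$, and in each term
move the crossing around the cup by an isotopy. This gives
\[
 \delta\Theta_{ij}=-\tau^\F c_i\otimes\theta_j-\tau^\E c_j\otimes\theta_i .
\]
Since $\tau^\E$ and $\tau^\F$ commute, we get
\[
 \delta\big(\tau^\F\Theta_{ij}-\tau^\E\Theta_{ji}\big)
 =\big((\tau^\E)^2-(\tau^\F)^2\big)\,c_i\otimes\theta_j .
\]
The two squares are the same symmetric polynomial, evaluated on upward and on
downward dots. Dots pass through $c_i$ and $\theta_j$, so the right-hand side
vanishes. As $\delta$ is injective on $D_2$, the claim follows.
\end{proof}

\begin{prop}\label{prop_E1}
There is an algebra homomorphism $\HH_*(R)\to\mathsf{E}^1$ for which
multiplication $\HH_*(R)\otimes\Lambda\to\mathsf{E}^1$ is bijective. It places
$\HH_*(R_\beta)$ in filtration degree $\hgt\beta$, and raises homological degree
by $2\hgt\beta$ and internal degree by $2(\lambda+\rho,\beta)$.
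\end{prop}

\begin{proof}
Let $D_n^*$ be the homology of $G_n^*$ on $\cA_{\leq n}$, and let
$\widetilde G_n^*\subset G_n^*$ consist of the cycles of degree $n$ and all chains
of higher degree. With tensor products over $\cA_{\leq n}$, consider
\begin{equation}\label{eq_zigzag}
 L^*\otimes G_n\longleftarrow P_n^*\otimes G_n\longrightarrow G_n^*\otimes G_n
 \longleftarrow\widetilde G_n^*\otimes G_n\longrightarrow D_n^*[n]\otimes G_n .
\end{equation}
The second arrow is a quasi-isomorphism, because $P^*_{n-1}$ is free on words on
which $G_n$ is acyclic. The others are quasi-isomorphisms because $G_n$ is a
bounded below complex of free modules. Summed over $n$, all four are maps of dg
algebras. By Lemma~\ref{lem_coxeter} we obtain
\begin{equation}\label{eq_E1}
 \mathsf{E}^1\cong\bigoplus_n\Tor^{\cC_n}(D_n^*,D_n)[2n],
\end{equation}
with the product induced by horizontal composition. The Koszul sign $(-1)^{nm}$
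between the two suspensions is removed by rescaling the $n$th summand by
$(-1)^{n(n-1)/2}$.

Make $\cN^0$ monoidal by concatenating the upward and the downward parts
separately. By (U3), the sideways crossings make $\cN^0\to\bigoplus_n\cC_n$ a
monoidal functor. Lemma~\ref{lem_theta} says that $\bigoplus_nD_n$ restricts to
the regular bimodule $R$, with the product given by horizontal composition.

Applying $\psi$ gives the same description of $\bigoplus_nD^*_n$, except that its
product is formed with $\psi(\sigma)$ in place of $\sigma^{-1}$. For weights
$\sum m_i\alpha_i$ and $\sum m'_i\alpha_i$ the two differ by
$(-1)^{\sum m_im_i'}$. This sign is removed by rescaling the generators by
$(-1)^{\sum m_i(m_i-1)/2}$. We therefore have an algebra map from
$\HH_*(R)=\Tor^{\cN^0}(R,R)$ to \eqref{eq_E1}. Since $\cC_n$ is Morita equivalent
to $\cN^0_n\otimes\Pi$, the K\"unneth formula gives the stated bijection.
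\end{proof}

\subsection{Checking the relations of the current algebra}

Consider the Lie superalgebra
\[
 \mathfrak{l}=(\n\otimes\kk[z])\oplus(\mathfrak{b}\otimes\kk[z]\,dz)
 \subset\g\otimes\Omega .
\]
Grade it by giving a vector of weight $\alpha$ homological degree $2\hgt\alpha$
and internal degree $2(\lambda+\rho,\alpha)$, and adding the degrees in $\Omega$.

\begin{lem}[Bubbles and the differential]\label{lem_diff}
There is an isomorphism of bigraded algebras $U(\mathfrak{l})\cong\mathsf{E}^1$
with $e_i\otimes a\mapsto e_i(a)$ and $h_i\otimes d(z^k)\mapsto[p_{i,k}]$. Under
it, $d^1$ is the derivation that extends $X\mapsto[X,\varphi]$, where
\[
 \varphi=\sum_i\kappa_i\,f_i\otimes z^{\lambda_i}dz
\]
for certain signs $\kappa_i$.
\end{lem}

\begin{proof}
The endomorphism ring of $\F_j\E_j$ in $\cC_1$ is $\Pi[z,z']$, with $z$ on the
upward strand and $z'$ on the downward one. Both $D_1$ and $D_1^*$ are its
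quotient $\kk[z]$ by $z-z'$ and the bubbles. The corresponding summand of
\eqref{eq_E1} is the graded commutative algebra $\Omega\otimes\Lambda$, in which
$dz$ is the class of $z-z'$.

Multiplication by $[p_{i,k}]$ in $\mathsf{E}^1$, from the left or from the right,
is multiplication in this algebra by the class of the bubble placed on that side.
By \eqref{eq_slide} the left bubble minus the right bubble is $a_{ij}(z^k-z'^k)$.
Hence
\[
 \big[[p_{i,k}],e_j(a)\big]=a_{ij}\,e_j\big(d(z^k)\,a\big).
\]
The classes $[p_{i,k}]$ anticommute. With Proposition~\ref{prop_HH}, these
relations give a homomorphism $U(\mathfrak{l})\to\mathsf{E}^1$. It is bijective by
Proposition~\ref{prop_E1} and the PBW theorem.

Next consider the following chains in $L^*\otimes_\cA P_1$, which begin and end at
$\one$:
\[
 [\,\Ca_i\mid z^m\Cu_i\,],\qquad [\,\Ca_i\mid z-z'\mid z^m\Cu_i\,].
\]
The first arrow of \eqref{eq_zigzag} has a section, the Alexander--Whitney map,
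which cuts a chain in two in all possible ways. Only the cut next to $\Ca_i$
survives at the right-hand end of \eqref{eq_zigzag}. So these chains represent
$e_i(z^m)$ and $e_i(z^mdz)$, up to signs independent of $m$.

The outer faces of both chains vanish, because $L$ and $L^*$ vanish on $\F_i\E_i$.
The second chain is then a cycle, as $z-z'$ kills the cup and the cap. The
boundary of the first is
\[
 -[\Ca_i\,z^m\,\Cu_i]=-\epsilon_i^m[b_{i,\lambda_i+m+1}]
 =\epsilon_i^{\lambda_i+1}\,h_i\otimes z^{\lambda_i+m}dz,
\]
since $b_{i,k}=-\epsilon_i^kp_{i,k}/k$ modulo products of bubbles. Finally $d^1$
vanishes on $\Lambda$. Thus $d^1$ agrees with $[-,\varphi]$ on a set of
generators.
\end{proof}

\begin{defn}
Define a bigraded vector space $W_\lambda$ and an algebra $S_\lambda$ by
\[
 W_\lambda[1]=\operatorname{coker}\big([-,\varphi]\colon
 \n\otimes\kk[z]\to\mathfrak{b}\otimes\kk[z]\,dz\big),
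 \qquad S_\lambda=\Sym W_\lambda .
\]
Here $[1]$ raises homological degree by one.
\end{defn}

\begin{prop}\label{prop_E2}
The space $W_\lambda$ lies in even homological degrees and positive internal
degrees, and its part in homological degree $2k$ has graded dimension
\eqref{eq_count}. The second page of \eqref{eq_ss} is the exterior algebra on
$W_\lambda[1]$.
\end{prop}

\begin{proof}
Over the field $\kk(z)$, the element $\sum\kappa_iz^{\lambda_i}f_i$ is the
lowering operator of a principal $\mathfrak{sl}_2$-triple \cite{Kos}. The weights
of this triple on $\n$ are positive, so the lowering operator is injective on
$\n$. Hence $[-,\varphi]$ is injective on $\n\otimes\kk[z]$. It maps height $k+1$
to height $k$, and subtracting graded dimensions gives \eqref{eq_count}.

It follows that $H_*(\mathfrak{l})=W_\lambda[1]$, which is odd and abelian. In
characteristic zero, symmetrization $\Sym\mathfrak{l}\to U(\mathfrak{l})$ is an
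isomorphism of complexes, and $\Sym$ commutes with homology. This gives the last
statement.
\end{proof}

\section{Derived representations of $\Ud$}

\subsection{The algebra $A_\lambda$}

\begin{lem}[Positive degree]\label{lem_positive}
For $p>0$, the space $H_p(A_\lambda)$ lies in positive internal degrees.
\end{lem}

\begin{proof}
Write $A=A_\lambda$ and $H=H_\lambda$, and call a graded space positive if it lies
in positive internal degrees. Form the filtered bar complex with $H$ in place of
both $L$ and $L^*$. As an $\cN^+$-module, $H$ is a sum of shifts of $L$. So by
\eqref{eq_reduce}, $D_n$ is replaced by $D_n\otimes H$, with $\Pi$ acting on the
second factor. By \eqref{eq_zigzag}, the first page becomes the sum of the spaces
$\HH_*(R_\beta)\otimes\Tor^\Pi(H,H)$, with internal degree raised by
$2(\lambda+\rho,\beta)$. These are positive for $\beta\neq0$, by
Proposition~\ref{prop_HH}, and $\Tor_p^\Pi(H,H)$ is positive for $p>0$. Hence
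$\Tor_p^A(H,H)$ is positive for $p>0$.

This has two consequences. If $I$ is the fibre of $A\to H$, then $H\Lo_AI$ has
positive homology. If $M$ is a positive $H$-module, then
$H\Lo_AM\simeq(H\Lo_AH)\Lo_HM$ has positive homology.

Now argue by induction on $p$. Let $I_{<p}$ be the truncation of $I$ to
homological degrees less than $p$. It is a finite extension of shifts of positive
$H$-modules. The truncation triangle gives an exact sequence
\[
 H_{p+1}(H\Lo_AI_{<p})\longrightarrow H_p(A)\longrightarrow H_p(H\Lo_AI),
\]
whose outer terms are positive.
\end{proof}

\begin{thm}\label{thm_ring}
Let $\g$ be of type $A$, $D$ or $E$ and let $\lambda$ be dominant. Then
$H_*(A_\lambda)$ is isomorphic to the polynomial ring $S_\lambda$, whose
generators are counted by \eqref{eq_count}. Moreover $A_\lambda$ is equivalent, as
a graded $E_2$-algebra, to the commutative algebra $S_\lambda$ with zero
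differential.
\end{thm}

\begin{proof}
Write $A=A_\lambda$ and $W=W_\lambda$. In this proof subscripts denote internal
degree. The ring $H_*(A)$ is graded commutative, since $A$ is an $E_2$-algebra. By
Lemma~\ref{lem_positive} we may use dg algebra models that are the sum of $\kk$
and a part in positive internal degrees. The reduced bar construction of $A$ then
computes $T$.

We construct subspaces $W'_d\subset H_*(A)_d$, isomorphic to $W_d$, by induction
on $d$. Suppose that $S=\Sym W'_{<d}\to H_*(A)$ is bijective in degrees less than
$d$. The space $W'_{<d}$ has a finite homogeneous basis $y_1,\dots,y_m$. Each
$\kk[y_k]$ is a free associative algebra, and the multiplication
$A^{\otimes m}\to A$ of an $E_2$-algebra is a map of associative algebras. So the
map on homology is induced by a map of dg algebras
\[
 \phi\colon S=\kk[y_1]\otimes\dots\otimes\kk[y_m]
 \longrightarrow A^{\otimes m}\longrightarrow A,
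\]
after a cofibrant replacement of $S$.

On bar constructions, $\phi$ induces a map of coalgebras
$\phi_*\colon\bigwedge(W'_{<d}[1])\to T$, which is bijective in degrees less than
$d$. An element of its kernel in degree $d$ is therefore primitive. The primitives
of the exterior coalgebra have degree less than $d$, so $\phi_*$ is injective in
degree $d$.

By Proposition~\ref{prop_E2}, the even part of $\mathsf{E}^2_d$ is spanned by
products of two or more generators. It thus has the same dimension as the even
part of $\bigwedge(W'_{<d}[1])_d$, which injects into $T_d$. So the whole even
part of $\mathsf{E}^2_d$ survives. Every differential has an even source or an
even target, and hence all higher differentials vanish in degree $d$. It follows
that the cokernel of $\phi_*$ in degree $d$ is isomorphic to $W_d[1]$.

In degree $d$, tensors of length at least two in the bar construction involve only
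lower degrees, where $\phi$ is a quasi-isomorphism. So the cone of the map of bar
constructions in degree $d$ is quasi-isomorphic to the cone of $\phi_d$ shifted by
one. The cone of $\phi_d$ therefore has homology $W_d$. Both $W_d$ and $S_d$ are
even, so we get an exact sequence
\[
 0\longrightarrow S_d\longrightarrow H_*(A)_d\longrightarrow W_d\longrightarrow0 .
\]
A splitting defines $W'_d$. This completes the induction and proves
$H_*(A)\cong S_\lambda$.

For the last statement we use the method of even cells from \cite{Lur2}; a
formality theorem of the same kind is in \cite{Hor}. Consider connective augmented
$E_2$-algebras over $\kk$ whose augmentation ideals lie in positive internal
degrees. A map between such algebras has a relative cell structure with one cell
for each basis element of its relative $E_2$-homology. Also, $E_2$-homology is the
reduced homology of the twofold bar construction, shifted down by two. See
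\cite[Sections~11 and~13]{GKR} for both facts.

The twofold bar construction of $S_\lambda$ has homology $\Sym(W[2])$. So
$S_\lambda$ is obtained from the free $E_2$-algebra on $W$ by attaching cells
indexed by a basis of $\Sym^{\geq2}(W[2])[-2]$, and these cells are even. Map the
free algebra to $A$ using $W\cong W'$. The obstruction to extending over an even
cell lies in the odd homology of $A$, which is zero. We obtain an $E_2$-map
$S_\lambda\to A$, and it induces the ring isomorphism already found.
\end{proof}

\begin{rem}
Put $v=q^2$ and $(a;v)_\infty=\prod_{j\geq0}(1-av^j)$, and let $t$ record half the
homological degree. The Poincar\'e series of $A_\lambda$ is
\[
 \frac{1}{(v;v)_\infty^{\,r}}\prod_{\alpha>0}
 \frac{(t^{\hgt\alpha-1}v^{(\lambda+\rho,\alpha)};v)_\infty}
      {(t^{\hgt\alpha}v^{(\lambda+\rho,\alpha)+1};v)_\infty}.
\]
For $\lambda=0$, recall that the number of roots of height $m$ minus the number of
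height $m+1$ is the multiplicity of $m$ as an exponent \cite{Kos}. So each
exponent $m$ contributes generators of homological degree $2m$, one in each of the
internal degrees $2m+2,2m+4,\dots$.
\end{rem}

\subsection{Categorifications of $V_\lambda$}

\begin{defn}
A \emph{derived 2-representation} of $\Ud$ is a dg category
$\cV=\bigoplus_\mu\cV_\mu$ with the structure of a left $\DU$-module. It is
\emph{isotypic of highest weight $\lambda$} if $\cV_\mu=0$ for
$\mu\not\leq\lambda$, and $\cV$ is generated under colimits by the objects $XM$,
with $X$ a word and $M\in\cV_\lambda$.
\end{defn}

A graded action of $\Ud$ by exact functors on small abelian categories gives a
derived 2-representation on the ind-completions of their bounded derived
categories. An \emph{$S_\lambda$-linear} dg category is a module over the monoidal
dg category $D(S_\lambda)$.

\begin{thm}\label{thm_class}\
\begin{enumerate}[(a)]
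\item The assignment $\cV\mapsto\cV_\lambda$ is an equivalence from isotypic
derived 2-representations of highest weight $\lambda$ to $S_\lambda$-linear dg
categories. It induces equivalences on the dg categories of morphisms.
\item A derived 2-representation with finitely many nonzero weight categories has
a finite filtration by full subrepresentations whose successive Verdier quotients
are isotypic.
\end{enumerate}
\end{thm}

\begin{proof}
Modules over $\DU$ whose weights are at most $\lambda$ are the same as modules
over $\cQ_\lambda$. By Lemma~\ref{lem_quotient} and Theorem~\ref{thm_ring} there
is a monoidal equivalence $\cQ_\lambda(\lambda,\lambda)\simeq D(S_\lambda)$. For
an $S_\lambda$-linear dg category $\cM$ put
\[
 \operatorname{Ind}\cM=\bigoplus_\mu\cQ_\lambda(\lambda,\mu)\otimes_{D(S_\lambda)}\cM .
\]
This is isotypic, with highest weight category $\cM$. For any $\cQ_\lambda$-module
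$\cV$, morphisms $\operatorname{Ind}\cM\to\cV$ are the same as $S_\lambda$-linear
functors $\cM\to\cV_\lambda$.

Let $\cV$ be isotypic. The counit $\Phi\colon\operatorname{Ind}\cV_\lambda\to\cV$
is an equivalence in weight $\lambda$. If $X$ is a word with right adjoint
$X^\vee$, and $M$ has weight $\lambda$, then $\Hom(XM,N)\simeq\Hom(M,X^\vee N)$ is
computed in weight $\lambda$. So $\Phi$ is fully faithful on maps out of the
objects $XM$. These generate both sides under colimits, so $\Phi$ is an
equivalence. This proves (a).

For (b), let $\lambda$ be a maximal weight of $\cV$. All the $\E_i$ kill
$\cV_\lambda$. If $\lambda_i<0$, a shift of $\one_\lambda$ would be a summand of
$\F_i\E_i\one_\lambda$, so $\lambda$ is dominant. By (U3), the subrepresentation
generated by $\cV_\lambda$ is generated by the objects $\F_\bi M$, and so it is
isotypic. The quotient has fewer weights, and we conclude by induction.
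\end{proof}

The universal example corresponds to $\cM=D(S_\lambda)$. By
Lemma~\ref{lem_quotient}(c), its morphism spaces are obtained from those of the
universal additive 2-representation by extending scalars from $H_\lambda$ to
$S_\lambda$. For $\mathfrak{sl}_2$ the additive one is given by the equivariant
cohomology rings of \cite{Lau2}; see \cite[Section~5.2]{Rou}. So for
$0\leq k\leq N$,
\[
 H_*\End_{\cQ_N}(\F^{(k)}\one_N)\cong
 H^*_{GL(N)}(Gr(k,N))\otimes\kk[u_{N+2},u_{N+3},\dots].
\]
At the other extreme is the \emph{minimal} derived 2-representation, for which
$\cM=D(\kk)$ and $S_\lambda$ acts through its augmentation.

\begin{cor}[Schur's lemma]\label{cor_schur}
The endomorphisms of the minimal derived 2-representation of highest weight
$\lambda$ form the derived category of the exterior algebra on $W_\lambda[1]$. The
$\Ext$ algebra of the identity is $\Sym(W_\lambda^*[-2])$, where $W_\lambda^*$ is
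the graded dual. For $\lambda=0$, each basic invariant of $\g$ of degree $d$
contributes generators of cohomological degree $2d$, one in each of the internal
degrees $-2d,-2d-2,\dots$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm_class}, the endomorphisms are the $S_\lambda$-linear
endofunctors of $D(\kk)$. These are the modules over
$\kk\Lo_{S_\lambda}\kk\simeq\bigwedge(W_\lambda[1])$, and the identity is the
module $\kk$. The Koszul resolution computes its $\Ext$ algebra. The degrees of
the basic invariants are the exponents plus one.
\end{proof}

\begin{rem}
On an isotypic 2-representation of highest weight $0$, all the $\E_i$ and $\F_i$
act by zero. Nevertheless $D(S_0)$ carries two inequivalent such actions, in which
$S_0$ acts tautologically and through $\kk$. So a derived action of $\Ud$ cannot
be recovered from its weight categories, the functors $\E_i$ and $\F_i$, and the
action of the KLR algebras.
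\end{rem}

\begin{rem}\label{rem_period}
For $\mathfrak{sl}_2$, consider the complex
\[
 \one_0\xrightarrow{\ \Cu\ }\F\E\one_0\xrightarrow{\ z-z'\ }\F\E\one_0
 \xrightarrow{\ \Ca\ }\one_0 .
\]
Its middle terms vanish in $\cQ_0$. There it is the cone of a class of homological
degree $2$ and internal degree $4$, which by \eqref{eq_sl2} is a multiple of
$u_2$. Now take the representation on bounded derived categories of modules over
the ordinary cohomology rings $H^*(Gr(k,2))$. Its layer of highest weight $0$ is
the singularity category of $H=\kk[\xi]/(\xi^2)$. The complex above acts as the
exact sequence of bimodules
\[
 0\to H\to H\otimes H\xrightarrow{\ \xi\otimes1-1\otimes\xi\ }H\otimes H\to H\to0 .
\]
So $u_2$ acts invertibly on this layer, and up to a scalar it is the usual
periodicity isomorphism.
\end{rem}

\begin{thebibliography}{99}\small

\bibitem{AH} M.~Abel and M.~Hogancamp, Categorified Young symmetrizers and stable
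homology of torus links II, arXiv:1510.05330.

\bibitem{BHLW} A.~Beliakova, K.~Habiro, A.~D.~Lauda and B.~Webster, Current
algebras and categorified quantum groups, arXiv:1412.1417.

\bibitem{Br1} J.~Brundan, On the definition of Kac--Moody 2-category,
\emph{Math. Ann.} 364 (2016).

\bibitem{Br2} J.~Brundan, Graded triangular bases, arXiv:2305.05122.

\bibitem{BKM} J.~Brundan, A.~Kleshchev and P.~J.~McNamara, Homological properties
of finite type Khovanov--Lauda--Rouquier algebras, \emph{Duke Math. J.} 163
(2014).

\bibitem{Cau} S.~Cautis, Clasp technology to knot homology via the affine
Grassmannian, \emph{Math. Ann.} 363 (2015).

\bibitem{CKL} S.~Cautis, J.~Kamnitzer and A.~Licata, Coherent sheaves and
categorical $\mathfrak{sl}_2$ actions, \emph{Duke Math. J.} 154 (2010).

\bibitem{CL} S.~Cautis and A.~D.~Lauda, Implicit structure in 2-representations of
quantum groups, \emph{Selecta Math.} 21 (2015).

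\bibitem{CR} J.~Chuang and R.~Rouquier, Derived equivalences for symmetric groups
and $\mathfrak{sl}_2$-categorification, \emph{Ann. of Math.} 167 (2008).

\bibitem{Dr} V.~Drinfeld, DG quotients of DG categories, \emph{J. Algebra} 272
(2004).

\bibitem{GKR} S.~Galatius, A.~Kupers and O.~Randal-Williams, Cellular
$E_k$-algebras, arXiv:1805.07184.

\bibitem{GNR} E.~Gorsky, A.~Negu\c{t} and J.~Rasmussen, Flag Hilbert schemes,
colored projectors and Khovanov--Rozansky homology, arXiv:1608.07308.

\bibitem{Hog1} M.~Hogancamp, A polynomial action on colored $\mathfrak{sl}_2$ link
homology, arXiv:1405.2574.

\bibitem{Hog2} M.~Hogancamp, Categorified Young symmetrizers and stable homology
of torus links, arXiv:1505.08148.

\bibitem{Hor} G.~Horel, $E_2$ formality via obstruction theory, arXiv:2407.16236.

\bibitem{KK} S.-J.~Kang and M.~Kashiwara, Categorification of highest weight
modules via Khovanov--Lauda--Rouquier algebras, \emph{Invent. Math.} 190 (2012).

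\bibitem{Kato} S.-I.~Kato, Duality for representations of a Hecke algebra,
\emph{Proc. Amer. Math. Soc.} 119 (1993).

\bibitem{Kel} B.~Keller, Invariance and localization for cyclic homology of DG
algebras, \emph{J. Pure Appl. Algebra} 123 (1998).

\bibitem{KL1} M.~Khovanov and A.~D.~Lauda, A diagrammatic approach to
categorification of quantum groups I, \emph{Represent. Theory} 13 (2009).

\bibitem{KL3} M.~Khovanov and A.~D.~Lauda, A categorification of quantum
$\mathfrak{sl}(n)$, \emph{Quantum Topol.} 1 (2010).

\bibitem{KS} A.~Kleshchev and D.~Steinberg, Homomorphisms between standard modules
over finite-type KLR algebras, \emph{Compos. Math.} 153 (2017).

\bibitem{Kos} B.~Kostant, The principal three-dimensional subgroup and the Betti
numbers of a complex simple Lie group, \emph{Amer. J. Math.} 81 (1959).

\bibitem{Lau1} A.~D.~Lauda, A categorification of quantum $\mathfrak{sl}(2)$,
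\emph{Adv. Math.} 225 (2010).

\bibitem{Lau2} A.~D.~Lauda, Categorified quantum $\mathfrak{sl}(2)$ and
equivariant cohomology of iterated flag varieties, \emph{Algebr. Represent.
Theory} 14 (2011).

\bibitem{LM} R.~Laugwitz and V.~Miemietz, Pretriangulated 2-representations via dg
algebra 1-morphisms, \emph{Doc. Math.} 30 (2025).

\bibitem{LS} M.~Linckelmann and S.~Schroll, A two-sided $q$-analogue of the
Coxeter complex, \emph{J. Algebra} 289 (2005).

\bibitem{Lur} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem{Lur2} J.~Lurie, Rotation invariance in algebraic $K$-theory, preprint,
2015.

\bibitem{Rou} R.~Rouquier, 2-Kac--Moody algebras, arXiv:0812.5023.

\bibitem{SVV} P.~Shan, M.~Varagnolo and E.~Vasserot, On the center of quiver Hecke
algebras, \emph{Duke Math. J.} 166 (2017).

\bibitem{Sol} L.~Solomon, Invariants of finite reflection groups, \emph{Nagoya
Math. J.} 22 (1963).

\bibitem{Web1} B.~Webster, Knot invariants and higher representation theory,
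\emph{Mem. Amer. Math. Soc.} 250 (2017).

\bibitem{Web2} B.~Webster, Unfurling Khovanov--Lauda--Rouquier algebras,
arXiv:1603.06311.

\bibitem{Zhou} F.~Zhou, BGG resolutions, Koszulity, and stratifications, part I:
the nilBrauer algebra, arXiv:2402.06890.

\end{thebibliography}

\end{document}
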